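\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bV}{\mathbb V}
\newcommand{\cO}{\mathcal O}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ddc}{dd^c}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}

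\title[A volume bound in the linear Chern--Hopf--Thurston conjecture]{A volume bound in the linear\\ Chern--Hopf--Thurston conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a complex projective manifold of dimension $n$ whose fundamental group has a large linear representation. Deng and Wang proved that $(-1)^n\chi(X)\geq 0$. We show that the Euler characteristic in fact bounds the canonical volume: $K_X^n\leq C\cdot(-1)^n\chi(X)$. One can take $C=n^n$ for representations in positive characteristic, and $C=C_n(rd)^{18n}$ for representations of rank $r$ over a number field of degree $d$. In each of these classes, the manifolds of general type with a given Euler characteristic therefore form finitely many deformation families. Over an arbitrary field, the Chern--Hopf--Thurston inequality is strict whenever $X$ is of general type.

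The proof combines a lower bound for the number of zeros of a twisted multivalued one-form with a central limit argument for the Hodge numbers of tensor powers of a variation of Hodge structure.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The following problem goes back to Hopf and Chern for manifolds of non-positive curvature, and to Thurston in general.

\begin{conj}[Chern--Hopf--Thurston]\label{conj}
A closed aspherical manifold $X$ of dimension $2n$ satisfies $(-1)^n\chi(X)\geq 0$.
\end{conj}

It was proved for K\"ahler hyperbolic manifolds by Gromov \cite{Gro}, and for K\"ahler manifolds of non-positive curvature by Cao--Xavier \cite{CX} and Jost--Zuo \cite{JZ}. For a projective manifold $X$, curvature can be replaced by a condition on the fundamental group. A representation $\rho\colon\pi_1(X)\to\GL(r,K)$ is \emph{large} if its pullback to the normalization of each positive-dimensional subvariety has infinite image. For instance, if $X$ is aspherical, every representation with finite kernel is large. Following work of Arapura--Wang \cite{AW}, Deng and Wang \cite{DW} showed that a large representation over any field forces $(-1)^{\dim X}\chi(X)\geq 0$.

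In the classical examples the Euler characteristic carries much more information than a sign. For locally Hermitian symmetric manifolds it is proportional to the volume. For surfaces of general type, the Bogomolov--Miyaoka--Yau inequality $K_X^2\leq 3\chi(X)$ shows that it determines a minimal surface up to finitely many deformation types. In higher dimension, Yau's inequality \cite{Yau} involves $c_1^{n-2}c_2$ instead of the top Chern class. Our main result restores the comparison between volume and Euler characteristic in every dimension, in the setting of \cite{DW}.

\begin{theorem}\label{thm:main}
Let $X$ be a projective manifold of dimension $n$, and let $\rho\colon\pi_1(X)\to\GL(r,K)$ be a large representation.
\begin{enumerate}
\item[(i)] If $\mathrm{char}(K)>0$, then $K_X^n\leq n^n\,(-1)^n\chi(X)$.
\item[(ii)] If $K$ is a number field of degree $d$, then
\[
K_X^n\leq C_n\,(rd)^{18n}\,(-1)^n\chi(X),
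\]
where $C_n$ depends only on $n$.
\item[(iii)] For any field $K$, if $X$ is of general type, then $(-1)^n\chi(X)>0$.
\end{enumerate}
\end{theorem}

The representation need not be semisimple, rigid or discrete, and the cotangent bundle of $X$ need not be nef. Since $X$ contains no rational curve, $K_X$ is nef, and it is ample if $X$ is of general type. In particular $K_X^n=\vol(K_X)\geq0$.

\begin{corollary}\label{cor:finite}
Fix $n$ and $R$. Consider the $n$-dimensional projective manifolds of general type which have a large representation, either in positive characteristic, or of rank $r$ over a number field of degree $d$ with $rd\leq R$.
\begin{enumerate}
\item[(i)] Those with a given Euler characteristic form finitely many deformation families.
\item[(ii)] All their Chern numbers, and all their Betti numbers over any field, are bounded in absolute value by $C(n,R)\,|\chi(X)|$.
\end{enumerate}
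In particular, a subgroup of $\GL(r,\overline\Q)$ is the fundamental group of only finitely many aspherical projective manifolds of general type, up to deformation.
\end{corollary}

\begin{proof}[Proof of Corollary \ref{cor:finite} assuming Theorem \ref{thm:main}]
Canonically polarized $n$-folds of bounded volume form a bounded family \cite{KM}, which gives (i). The last assertion follows, because the dimension and the Euler characteristic of a closed aspherical manifold are determined by its fundamental group.

For (ii), $H=mK_X$ is very ample for some $m=m(n)$ \cite{Dem93}. Then $\Omega^1_X(2H)$ is globally generated, so all intersection numbers of $H$ and the Chern classes of $X$ are bounded by a dimensional constant times $K_X^n$. This applies to the Euler characteristics of the smooth linear sections of $X$. By the Lefschetz hyperplane theorem and Poincar\'e duality, these bound the Betti numbers.
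\end{proof}

\subsection{Sketch of the proof}
Write $c_i=c_i(\Omega_X^1)$, so that $c_n=(-1)^n\chi(X)$. Suppose that on a finite ramified cover $\pi\colon Y\to X$ the bundle $\pi^*\Omega^1_X\otimes L$ has a section with finitely many zeros, where $L$ is nef. If the volume were large, some pluricanonical form would vanish to high order at all these zeros. A root of this form would then contradict a vanishing theorem of Kodaira--Akizuki--Nakano type. This yields
\begin{equation}\label{eq:intro}
\vol(K_X)\leq \frac{n^n}{\deg\pi}\int_Y c_n(\pi^*\Omega_X^1\otimes L).
\end{equation}

\textbf{Case (i):} $\mathrm{char}(K)>0$. Multivalued one-forms provide such a section with $L$ trivial, and \eqref{eq:intro} is the desired inequality.

\textbf{Cases (ii) and (iii):} $\mathrm{char}(K)=0$. Now a Higgs field is needed as well, and it provides sections only after a definite twist. We arrange that the right-hand side of \eqref{eq:intro} is a universal combination of the numbers $c_{n-j}\Lambda^j$, where $\Lambda$ is the Griffiths line bundle of a complex variation of Hodge structure $V$. These numbers are bounded in terms of $c_n$ in two steps.
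\begin{itemize}
\item We show that each Hodge-graded piece of the de Rham complex of \emph{any} variation of Hodge structure on $X$ has Euler characteristic of sign $(-1)^n$. To do so, we inflate a K\"ahler metric near the diagonal of $X\times X$, after passing to finite covers, and use that the Hodge norm of a primitive class depends only on the K\"ahler class.
\item Applied to $V^{\otimes m}$, this gives a positive measure on $\Z$ of known total mass. As $m\to\infty$, its rescaled Fourier transform tends to a Gaussian times a polynomial whose coefficients are the numbers $c_{n-j}\Lambda^j$.
\end{itemize}
Finally, to obtain the uniform constant in (ii), we construct a suitable Higgs bundle of bounded rank.

\subsection{Relation with earlier work}
The structure theory of large representations that we use was developed for the Shafarevich conjecture in \cite{Eys04,EKPR,DY23,DY24}, and was applied to Conjecture \ref{conj} in \cite{DW}. We do not use the vanishing cycle functor of \cite{DW}, nor the non-negativity theorem proved there.

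Inequality \eqref{eq:intro} is a quantitative and twisted form of the theorem of Popa and Schnell \cite{PS} that a one-form on a variety of general type has a zero; see also \cite{Vil}. The idea of mapping a Koszul complex to that of a cyclic cover comes from their work and from that of Viehweg and Zuo. The exponent $n$ enters as in the Brian\c con--Skoda theorem.

The sign of $\chi(X,\Omega^p_X)$ is known under the hypotheses of \cite{Gro,CX,JZ}, and for $p=n$ in the complex linear case by \cite{DWK}. Chern number inequalities were derived from $L^2$-vanishing by Eyssidieux \cite{Eys99}, with coefficients in variations of Hodge structure, and by Li \cite{Li}. Lower bounds for Euler characteristics of perverse sheaves have recently been studied on ball quotients \cite{AM} and under nefness of the logarithmic cotangent bundle \cite{AMP}.

We do not remove the linearity hypothesis, and our constants are not claimed to be optimal. Compact ball quotients satisfy $K_X^n=(n+1)^{n-1}c_n$, which suggests the following.

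\begin{question}
Does $K_X^n\leq (n+1)^{n-1}(-1)^n\chi(X)$ hold for every projective manifold with large fundamental group?
\end{question}

\subsection*{Notation and Convention}
\begin{itemize}
\item $X$ is a connected projective manifold of dimension $n\geq1$. Subvarieties are closed and irreducible. A \emph{finite cover} is a finite surjective morphism from a normal irreducible variety; it may be ramified.
\item Variations of Hodge structure (VHS) are polarized, and variations of mixed Hodge structure (VMHS) are graded-polarized.
\item We write $\ddc=i\partial\bar\partial$, and $|\partial f|^2$ for the form $i\partial f\wedge\bar\partial f$.
\item $E\langle\lambda\rangle$ is the formal twist of a vector bundle $E$ by a real $(1,1)$-class $\lambda$; see \cite[\S6.2]{Laz}.
\item $C_n$ denotes a positive constant depending only on $n$, which may change from line to line.
\end{itemize}

\section{Preliminaries}

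\subsection{Higgs bundles}\label{sec:higgs}
We recall some facts from \cite[\S\S1--4]{Sim}. Harmonic metrics identify semisimple complex local systems with polystable Higgs bundles $(E,\theta)$ with vanishing rational Chern classes, compatibly with pullback to other projective manifolds. The flat connection is $D=D'+D''$, with $D'=\partial+\theta^*$ and $D''=\bar\partial+\theta$. The K\"ahler identities and the $D'D''$-lemma hold. In particular, a one-form is harmonic if and only if it is killed by $D'$ and $D''$, a condition preserved by pullback.

The curvature of $E$ is $-[\theta,\theta^*]$, and the \emph{energy form} $i\tr(\theta\wedge\theta^*)$ is closed and semipositive. Along a suitable sequence $t\to0$, the harmonic bundles of $(E,t\theta)$ converge, up to unitary gauge, to that of a $\C$-VHS, and their energy forms converge weakly \cite[Lemma 2.8 and Theorem 3]{Sim}.

For a $\C$-VHS $V$ with Hodge bundles $E^p=F^p/F^{p+1}$, set
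\[
\Lambda_V=\sum_p p\,c_1(E^p).
\]
This is the class of the Griffiths line bundle. It is represented by $1/2\pi$ times the energy form, so it is nef. By shifting the Hodge indices on the irreducible summands of $V$, which does not change $\Lambda_V$, we may assume $0\leq p<\operatorname{rank}V$.

We call a Higgs bundle \emph{of flat type} if it is an iterated extension of polystable Higgs bundles with vanishing rational Chern classes.

\begin{lemma}\label{lem:nef}
If $(E,\theta)$ is of flat type and has rank $N$, there is a $\C$-VHS $V$ of rank $N$ such that $\End(E)\langle 2\Lambda_V\rangle$ is nef.
\end{lemma}

\begin{proof}
Nefness is stable under extensions, so we may assume $(E,\theta)$ polystable. Let $T_t$ be the energy form of $(E,t\theta)$. The curvature of the corresponding harmonic metric on $E$ lies between $-T_t$ and $T_t$ in the sense of Griffiths. Hence $\End(E)\langle[T_t]/\pi\rangle$ is nef. Let $t\to0$, and take for $V$ the limiting variation.
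\end{proof}

\subsection{Multivalued one-forms and the factorization map}
We regard a \emph{multivalued one-form} $\eta$ on $X$ as a finite Galois cover $\pi_0\colon X_0\to X$ together with a Galois-stable family of sections $\eta_1,\dots,\eta_l$ of $\pi_0^*\Omega_X^1$. We say that $\eta$ \emph{kills} $v\in T_xX$ if all the $\eta_i$ do so at the points above $x$. The form $i\sum\eta_j\wedge\bar\eta_j$ descends to a continuous, closed, semipositive form $T_\eta$ on $X$, whose kernel consists of the vectors killed by $\eta$.

The following theorem rests on \cite{GS}. See \cite[\S\S3 and 5]{Eys04} and \cite[\S\S3--4]{DY23}, applied to the whole character variety; see also \cite[\S\S2.4--2.5]{DW} and \cite[\S3]{DWK}.

\begin{theorem}[Eyssidieux; Deng--Yamanoi]\label{thm:fac}
Fix $r$. There is a surjective morphism $s\colon X\to S$ onto a normal projective variety with the following properties.
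\begin{enumerate}
\item[(i)] A subvariety $Z$ is contracted by $s$ if and only if every semisimple representation of $\pi_1(X)$ of rank $r$ over a non-archimedean local field of characteristic zero is bounded on the normalization of $Z$.
\item[(ii)] There are finitely many such representations $\tau_i$, with equivariant Lipschitz pluriharmonic maps $u_i$ from the universal cover of $X$ to Euclidean buildings, whose differentials define a multivalued one-form $\eta$ such that $T_\eta$ is the pullback of a current with continuous potentials in a K\"ahler class of $S$.
\item[(iii)] If $d_i$ is the distance from $u_i$ to a fixed point of the building, then $d_i$ is plurisubharmonic and $\sum_i\ddc d_i^2\geq T_\eta$.
\end{enumerate}
\end{theorem}

Let $Z$ be a subvariety and $k=\dim s(Z)$. By (ii), $T_\eta$ vanishes along the fibers of $s|_Z$, and $T_\eta^k$ is not identically zero on $Z$. Therefore
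\begin{equation}\label{eq:kernel}
\{v\in T_zZ:\ \eta\text{ kills }v\}=\ker d(s|_Z)_z\qquad\text{for general }z\in Z.
\end{equation}

We also use the following two consequences of largeness, which are \cite[Propositions 3.12 and 5.7]{DW}. They rely on \cite{DY24} and \cite{EKPR} respectively.

\begin{theorem}\label{thm:large}
Let $\rho\colon\pi_1(X)\to\GL(r,K)$ be large.
\begin{enumerate}
\item[(i)] If $\mathrm{char}(K)>0$, there is a multivalued one-form on $X$ whose restriction to each positive-dimensional subvariety is nonzero.
\item[(ii)] If $K=\C$, there is an $\R$-VMHS $\bV$ on $X$ with weights in $\{-1,0\}$ such that, for each subvariety $Z$ contracted by $s$, the period map of $\bV$ on the universal cover of the normalization of $Z$ has discrete fibers.
\end{enumerate}
\end{theorem}

In \cite{DW}, part (ii) is stated for a pair consisting of a $\C$-VHS and an $\R$-VMHS. We have added the first one and its conjugate, placed in weight $0$, to the second.

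\subsection{Immersive pairs}
\begin{definition}
Let $\eta$ be a multivalued one-form and $(E,\theta)$ a Higgs bundle on $X$. The pair $(\eta,\theta)$ is \emph{immersive on subvarieties} if each subvariety $Z$ has a smooth point $z$ such that no nonzero $v\in T_zZ$ is killed by both $\eta$ and $\theta$.
\end{definition}

\begin{lemma}\label{lem:imm}
In the situation of Theorem \ref{thm:large}(ii), the Higgs bundle $(\Gr_F\bV,\theta)$ is of flat type. With $\eta$ as in Theorem \ref{thm:fac}, the pair $(\eta,\theta)$ is immersive on subvarieties.
\end{lemma}

\begin{proof}
The weight filtration shows that $\Gr_F\bV$ is of flat type. The Higgs field $\theta$ is the differential of the period map. A holomorphic map with discrete fibers is an immersion on a dense open set. Apply this to a general fiber of $s|_Z$, and use \eqref{eq:kernel}.
\end{proof}

\section{Zeros of twisted one-forms and the volume}

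\subsection{A Koszul complex}
\begin{proposition}\label{prop:koszul}
Let $\pi\colon Y\to X$ be a finite cover and $L$ a nef line bundle on $Y$. If $\pi^*\Omega^1_X\otimes L$ has a section $\xi$ with finitely many zeros, then \eqref{eq:intro} holds.
\end{proposition}

\begin{proof}
Let $\mathfrak a\subset\cO_Y$ be the ideal of the zero scheme of $\xi$. The number $e=\int_Yc_n(\pi^*\Omega_X^1\otimes L)$ is the sum of the Samuel multiplicities of $\mathfrak a$ \cite[Example 4.3.4 and Proposition 14.1]{Ful}. In particular $e\geq0$.

Suppose that $\vol(\pi^*K_X)>n^ne$, and choose an ample $\Q$-line bundle $A$ on $Y$ with $\vol(\pi^*K_X-A)>n^ne$. The colength of $\mathfrak a^{nm}$ is $e(nm)^n/n!+o(m^n)$. Hence, for a large divisible $m$, there is a nonzero section
\[
\tau\in H^0\big(Y,\mathfrak a^{nm}\otimes\cO_Y(m(\pi^*K_X-A))\big).
\]
Take a finite cover $Y'\to Y$ on which $A$ becomes a line bundle and $\tau$ has an $m$-th root $\sigma$. Take a resolution $\widetilde Y\to Y'$ which is an isomorphism over the complement of a closed subset, whose preimage $G$ is a simple normal crossing divisor, and such that $\mathfrak a\cO_{\widetilde Y}=\cO(-F)$ is invertible. Let $f\colon\widetilde Y\to X$ be the induced map. Then
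\[
0\neq\sigma\in H^0\big(\widetilde Y,f^*K_X\otimes A^{-1}(-nF)\big).
\]

For $0\leq p\leq n$, put $N_p=A\otimes L^{n-p}$, the pullback of an ample line bundle on $Y'$. Exterior multiplication by $\xi$ defines two complexes, with terms
\[
\mathcal C^p=f^*\Omega_X^p\otimes N_p^{-1}(-pF),\qquad
\mathcal D^p=\Omega^p_{\widetilde Y}(\log G)\otimes N_p^{-1}.
\]
Pullback of forms gives an injective morphism of complexes $\mathcal C^\bullet\to\mathcal D^\bullet$. The complex $\mathcal C^\bullet$ is exact, because $\xi$ is a nowhere vanishing section of $f^*\Omega^1_X\otimes L(-F)$. So the image of $\sigma\in H^0(\mathcal C^n)$ in the hypercohomology group $\mathbb H^n(\mathcal D^\bullet)$ is zero.

On the other hand, the Kodaira--Akizuki--Nakano theorem for singular varieties, due to Guill\'en, Navarro Aznar, Puerta and Steenbrink \cite[Theorem 2]{Ste}, states that
\[
H^q\big(\widetilde Y,\Omega^p_{\widetilde Y}(\log G)(-G)\otimes B\big)=0\qquad(p+q>n)
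\]
for every ample line bundle $B$ on $Y'$. By Serre duality, $H^q(\mathcal D^p)=0$ for $p+q<n$. Thus $H^0(\mathcal D^n)\to\mathbb H^n(\mathcal D^\bullet)$ is injective. This forces $\sigma=0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} in the case when $\mathrm{char}(K)>0$}
Let $\eta_1,\dots,\eta_l\in H^0(X_0,\pi_0^*\Omega^1_X)$ be given by Theorem \ref{thm:large}(i). They induce holomorphic one-forms on a resolution $\widetilde X_0$ of $X_0$.

Let $C\to\widetilde X_0$ be a morphism from a smooth projective curve which is not contracted in $X_0$. The vectors $a\in\C^l$ for which $\sum a_i\eta_i$ pulls back to zero on $C$ form a proper linear subspace. A holomorphic one-form on $C$ vanishes exactly when its periods do, so this subspace depends only on the image of $H_1(C,\Z)$ in $H_1(\widetilde X_0,\Z)$. Only countably many subspaces therefore occur. For $a$ outside their union, the zero set of $\xi=\sum a_i\eta_i$ in $X_0$ contains no curve. Proposition \ref{prop:koszul} with $L=\cO_{X_0}$ gives $K_X^n\leq n^nc_n$. \qed

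\section{Plurisubharmonic exhaustions and Hodge numbers}

Let $M\to X$ be a Galois covering with group $\Gamma$, with the pullback of a K\"ahler metric $\omega$ on $X$. We call a function $f\colon M\to\R$ \emph{tame} if it is Lipschitz and, for each $\gamma\in\Gamma$, the function $f\circ\gamma-f$ is bounded. In this section we prove the following.

\begin{theorem}\label{thm:sign}
Suppose that $\pi_1(X)$ has a large complex representation. Then for every $\C$-VHS on $X$, with Hodge bundles $E^p$, and for every $p$,
\begin{equation}\label{eq:sign}
\sum_{j=0}^n(-1)^{n-j}\chi(X,\Omega_X^j\otimes E^{p-j})\geq0.
\end{equation}
\end{theorem}

It follows at once from Propositions \ref{prop:diag} and \ref{prop:exh} below.

\subsection{Inflating the diagonal}
\begin{proposition}\label{prop:diag}
Suppose that $\Gamma$ is residually finite and that $M$ has a smooth, tame, strictly plurisubharmonic exhaustion function $\ell$. Let $\Gamma_j$ be a decreasing sequence of normal subgroups of finite index with trivial intersection. Put $X_j=M/\Gamma_j$ and $G_j=\Gamma/\Gamma_j$. Then for every $\C$-VHS $V$ on $X$,
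\[
\lim_{j\to\infty}\frac{\dim H^k(X_j,V)}{|G_j|}=0\qquad(k\neq n).
\]
Consequently, \eqref{eq:sign} holds.
\end{proposition}

\begin{proof}
We use Deligne's Hodge theory with coefficients in a VHS \cite[\S2]{Zuc}. The Hodge--de Rham spectral sequence degenerates, and Euler characteristics are multiplicative in \'etale covers. So the left-hand side of \eqref{eq:sign} equals
\[
|G_j|^{-1}\sum_k(-1)^{n-k}\dim\Gr_F^pH^k(X_j,V),
\]
and the second assertion follows from the first. By the Lefschetz decomposition, it suffices to show that
\[
b_j:=\dim P_j/|G_j|\longrightarrow0,
\]
where $P_j\subset H^k(X_j,V)$ is the primitive part and $k=n-e$ with $e\geq1$.

\smallskip
\emph{Step 1: a function of two points.} Let $\mathcal N=(M\times M)/\Gamma$, for the diagonal action. It contains the compact diagonal $\Delta\cong X$. Let $\omega_1,\omega_2$ be the pullbacks of $\omega$ from the two factors. Choose a smooth compactly supported function $\kappa\geq0$ on $M$ with $\sum_\gamma\kappa(\gamma x)^2\geq1$ for all $x$. The formula
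\[
\Psi(x,y)=\log\sum_{\gamma\in\Gamma}\kappa(\gamma x)^2e^{\ell(\gamma y)}
\]
defines a smooth exhaustion function on $\mathcal N$.

By tameness, the numbers $\ell(\gamma y)$ with $\gamma x\in\operatorname{Supp}\kappa$ differ from each other by a uniformly bounded amount. So the weights $\lambda_\gamma=\kappa(\gamma x)^2e^{\ell(\gamma y)-\Psi}$, whose sum is $1$, are at most a constant times $\kappa(\gamma x)^2$. We have
\begin{align*}
d\Psi&=\sum\lambda_\gamma\,d\big(2\log\kappa(\gamma x)+\ell(\gamma y)\big),\\
\ddc\Psi&\geq\sum\lambda_\gamma\,\ddc\big(2\log\kappa(\gamma x)+\ell(\gamma y)\big),
\end{align*}
where the sums are over the $\gamma$ with $\kappa(\gamma x)>0$. The forms $\kappa^2d\log\kappa$ and $\kappa^2\ddc\log\kappa$ are bounded. Hence there is a constant $B$ with
\[
B\omega_1+\ddc\Psi>0,\qquad |\partial\Psi|^2\leq B(\omega_1+\omega_2).
\]

\smallskip
\emph{Step 2: the inflated metric.} Fix a relatively compact tubular neighborhood $U$ of $\Delta$ in $\mathcal N$. Given $t\geq1$, choose a smooth function $g\colon\R\to\R$ such that $0\leq g'\leq t$ and $g''\geq-1/(2B)$, with $g'=t$ on $\Psi(U)$ and $g=0$ near $+\infty$. Put $a=Bt+1$ and
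\[
\omega'=a\omega_1+\omega_2+\ddc g(\Psi).
\]
By Step 1, $\omega'\geq\frac12(\omega_1+\omega_2)$. On $U$ we have
\begin{equation}\label{eq:inflate}
\omega'=t(B\omega_1+\ddc\Psi)+\omega_1+\omega_2,
\end{equation}
which is comparable to $t(\omega_1+\omega_2)$ uniformly in $t$.

The manifold $\mathcal N$ covers the compact manifold $\mathcal N_j=(X_j\times X_j)/G_j$, and each compact subset of $\mathcal N$ embeds in $\mathcal N_j$ for large $j$. Since $g(\Psi)$ has compact support, for large $j$ we may regard $\omega'$ as a K\"ahler form on $\mathcal N_j$, cohomologous to $a\omega_1+\omega_2$. Below, $C$ denotes constants independent of $t$ and $j$.

\smallskip
\emph{Step 3: a primitive class.} Let $P_j'\subset H^k(X_j,V^\vee)$ be the primitive part. The pairing $\int_{X_j}\langle\alpha,\alpha'\rangle\wedge\omega^e$ between $P_j$ and $P_j'$ is perfect, $G_j$-invariant and compatible with the Hodge decompositions. Taking dual bases, we obtain a class
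\[
\beta=\sum_i\alpha_i\boxtimes\alpha_i'\in H^{2k}(X_j\times X_j,V\boxtimes V^\vee)^{G_j}=H^{2k}(\mathcal N_j,V\boxtimes V^\vee)
\]
of pure Hodge type. It is killed by $\omega_1^{e+1}$ and by $\omega_2^{e+1}$, hence by $(a\omega_1+\omega_2)^{2e+1}$. Since $\dim\mathcal N_j-2k=2e$, it is primitive for the class $[\omega']$.

By the Hodge--Riemann relations, the squared $L^2$-norm of the harmonic representative of a primitive class of pure type is a cup product. It thus depends only on the K\"ahler class, and we may compute it with the product metric $a\omega_1+\omega_2$. Take the $\alpha_i$ orthonormal; then the $\alpha_i'$ are orthonormal up to a constant factor. Multiplying a metric on $X_j$ by $a$ multiplies the squared norms of $k$-forms by $a^e$. So the $\omega'$-harmonic representative $\beta'$ of $\beta$ satisfies
\begin{equation}\label{eq:norm}
\|\beta'\|_{\omega'}^2\leq C\,t^e\,b_j.
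\end{equation}

\smallskip
\emph{Step 4: restriction to the diagonal.} The contraction $V\otimes V^\vee\to\C$ on $\Delta$ extends to a flat map $\tr$ over $U$. Let $\Theta$ be the product of $\omega_1^e$ with a Thom form of $\Delta$ compactly supported in $U$. Then
\[
b_j=\Big|\int_\Delta\tr(\beta)\wedge\omega^e\Big|=\Big|\int_U\tr(\beta')\wedge\Theta\Big|\leq C\|\beta'\|_{\omega'}\|\Theta\|_{\omega'}.
\]
The form $\Theta$ has degree $2n+2e$, on a manifold of real dimension $4n$. So \eqref{eq:inflate} gives $\|\Theta\|_{\omega'}^2\leq Ct^{-2e}$. With \eqref{eq:norm}, we find $b_j\leq Ct^{-e}$ for all large $j$. Since $t$ is arbitrary, $b_j\to0$.
\end{proof}

\subsection{Construction of the exhaustion}
\begin{proposition}\label{prop:exh}
If $\pi_1(X)$ has a large complex representation, then some Galois covering of $X$ satisfies the hypotheses of Proposition \ref{prop:diag}.
\end{proposition}

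\begin{proof}
Take $\tau_i$, $d_i$, $\eta$ and $\bV$ as in Theorems \ref{thm:fac} and \ref{thm:large}(ii). Let $M$ be the covering defined by the common kernel of the $\tau_i$ and the monodromy of $\bV$. Its group $\Gamma$ is residually finite by Malcev's theorem.

\smallskip
\emph{Step 1: a K\"ahler class.} Let $V=\Gr^W\bV\otimes\C$, with Higgs field $\theta$ and energy form $T_1$. Let $H=\Hom(\Gr^W_0\bV,\Gr^W_{-1}\bV)$, a real VHS of weight $-1$.

Since $H_\C=H_\R\oplus F^0$, at each point the weight filtration of $\bV$ has a unique real splitting compatible with the Hodge filtration. On $M$, subtracting a fixed flat real splitting gives a smooth section $w$ of $H_\R$, whose image in $H_\C/F^0$ is holomorphic. Deck transformations change $w$ by flat sections. So the $(1,0)$-part $\delta$ of the flat derivative $dw$ descends to $X$. Holomorphicity says that $\bar\delta$ takes values in $F^0$, and Griffiths transversality says that $\delta$ takes values in $F^{-1}$. Thus $\delta$ takes values in $H^{-1,0}$. It follows that the semipositive form $T_2$ given by $v\mapsto|\delta(v)|^2$ is a constant multiple of $Q(dw,dw)$, where $Q$ is the polarization. In particular, $T_2$ is closed.

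The differential of the period map of $\bV$ kills $v$ if and only if $\theta(v)=0$ and $\delta(v)=0$. By Lemma \ref{lem:imm}, the continuous, closed, semipositive form
\[
T=T_\eta+T_1+T_2
\]
satisfies $\int_ZT^{\dim Z}>0$ for all subvarieties $Z$. By \cite{DP}, its class is K\"ahler. We may thus take $\omega=T+\ddc u$, with $u\in C^1(X)$.

\smallskip
\emph{Step 2: the non-archimedean part.} The functions $f_i=(1+d_i^2)^{1/2}$ are tame, by the triangle inequality. Since $d_i$ is plurisubharmonic,
\begin{equation}\label{eq:na}
\ddc f_i=\frac{d_i}{f_i}\,\ddc d_i+\frac{|\partial d_i|^2}{f_i^3}\geq\frac{\ddc d_i^2}{2f_i^3}.
\end{equation}

\smallskip
\emph{Step 3: the pure part.} For a flat frame $\epsilon=(\epsilon_1,\epsilon_2,\dots)$ of $V$ on $M$, consider the Busemann function
\[
\psi_\epsilon=\sum_k\log|\epsilon_1\wedge\dots\wedge\epsilon_k|^2,
\]
where the norms are taken in the Hodge metric $h$. Let $\psi$ be the maximum of the $\psi_\epsilon$ over the frames which are orthonormal at a base point $y_0$.

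The $\psi_\epsilon$ are uniformly Lipschitz. Changing $y_0$ changes $\psi$ by a bounded amount, as one sees by comparing orthonormal frames adapted to the same flag. So $\psi$ is tame. Moreover $\psi\geq0$: the determinant of $h$ in such a frame is $1$, and at any given point we may choose $\epsilon$ to diagonalize $h$ with decreasing eigenvalues.

Consider a geodesic $h(e^{\lambda A}\cdot,\cdot)$ in the space of Hermitian metrics, and write $A$ in an $h$-orthonormal basis adapted to the flag of $\epsilon$. The second derivative of $\log|\epsilon_1\wedge\dots\wedge\epsilon_k|^2$ at $\lambda=0$ is $\sum_{i\leq k<j}|A_{ij}|^2$. The Hodge metric is a pluriharmonic map to this space, with differential a multiple of $\theta+\theta^*$. Hence $\ddc\psi_\epsilon(v,\bar v)$ dominates a positive multiple of $\sum_{i\neq j}|\theta(v)_{ij}|^2$. Now $\theta(v)$ is nilpotent, and no nonzero nilpotent matrix is diagonal. By compactness, the last sum dominates a fixed positive multiple of $|\theta(v)|^2$. Therefore, for some $c>0$,
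\begin{equation}\label{eq:pure}
\ddc\psi\geq c\,T_1.
\end{equation}

\smallskip
\emph{Step 4: the mixed part.} This step is omitted if $H=0$. Let $b_1,\dots,b_q$ be a flat frame of $H_\R$ on $M$. Let $\zeta$ be the holomorphic section of $(H_\C/F^0)^{\oplus(q+1)}$ defined by $(w,b_1,\dots,b_q)$. The projection $H_\R\to H_\C/F^0$ multiplies Hodge norms by a constant, and the Gram determinant of the $b_i$ is constant. After scaling the $b_i$, we may therefore assume that the last $q$ entries of $\zeta$ have total norm at least $1$ everywhere.

For the Chern connection we have
\[
\nabla\zeta=(\delta,0,\dots,0)+O(|\theta|\,|\zeta|),
\]
and the curvature of $H_\C/F^0$ is bounded by a multiple of $T_1$. Deck transformations act on $(w,b_1,\dots,b_q)$ by constant invertible matrices. It follows that $\log|\zeta|^2$ is tame and non-negative.

The component of $(\delta(v),0,\dots,0)$ orthogonal to $\zeta$ has norm at least $|\delta(v)|/|\zeta|$. The usual formula for the logarithm of the norm of a holomorphic section gives, for some $c,C>0$,
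\begin{equation}\label{eq:mixed}
\ddc\log|\zeta|^2\geq c\,|\zeta|^{-4}\,T_2-C\,T_1.
\end{equation}

\smallskip
\emph{Step 5: conclusion.} Put $f=\sum_if_i+\log|\zeta|^2+B\psi$ with $B$ large. This function is tame and non-negative. By \eqref{eq:na}, \eqref{eq:pure} and \eqref{eq:mixed}, we have $k\,\ddc f\geq e^{-kf}T$ for large $k$. So $F=e^{kf}$ satisfies
\[
\ddc F\geq |\partial F|^2/F+T.
\]

To obtain an exhaustion we add a small multiple of a distance-like function, as in \cite[\S4]{Eys04}. Let $\nu$ be a smooth, tame, non-negative exhaustion of $M$ with bounded Hessian. One is obtained by interpolating the word length of $\Gamma$ with an invariant partition of unity. Put $G=u+\varepsilon\nu+B'$. For $\varepsilon$ small and $B'$ large,
\[
G\geq1,\qquad T+\ddc G\geq\omega/2,\qquad|\partial G|^2/G\leq\omega/4.
\]
Then $\ell=\log(F+G)$ is a tame exhaustion. The Cauchy--Schwarz inequality
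\[
\frac{|\partial(F+G)|^2}{F+G}\leq\frac{|\partial F|^2}{F}+\frac{|\partial G|^2}{G}
\]
shows that $\ddc\ell\geq\omega/(4(F+G))$.

Finally, Richberg's theorem \cite[I.5.21]{Dem} gives a smooth strictly plurisubharmonic function within distance $1$ of $\ell$. It is constructed as a regularized maximum of local convolutions of $\ell$, corrected by arbitrarily small smooth terms. So it may be taken Lipschitz, and it is then tame.
\end{proof}

\section{Tensor powers of a $\C$-VHS and positivity}

\subsection{A central limit argument}
The next inequality is of Arakelov type. Its constant depends only on the dimension and the rank.

\begin{proposition}\label{prop:clt}
Suppose that $\pi_1(X)$ has a large complex representation. Let $V$ be any $\C$-VHS of rank $N$ on $X$, and let $\Lambda=\Lambda_V$. Then
\[
|c_{n-j}\Lambda^j|\leq C_nN^{3j}\,c_n\qquad(0\leq j\leq n).
\]
\end{proposition}

\begin{proof}
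Let $E^p$, for $0\leq p<N$, be the Hodge bundles of $V$. Let $h_{m,p}$ be the left-hand side of \eqref{eq:sign} for $V^{\otimes m}$. By Theorem \ref{thm:sign}, $h_{m,p}\geq0$. Moreover $\sum_ph_{m,p}=N^mc_n$. Hence
\begin{equation}\label{eq:fourier}
\Big|\sum_ph_{m,p}e^{pz}\Big|\leq N^mc_n\qquad(z\in i\R).
\end{equation}

Let $x_1,\dots,x_n$ be the Chern roots of $\Omega_X^1$. By the Riemann--Roch theorem,
\[
\sum_ph_{m,p}e^{pz}=\int_XA(z)\,\Phi(z)^m,
\]
where $\Phi(z)=\sum_pe^{pz}\ch(E^p)$ and
\[
A(z)=\prod_{i=1}^n\frac{x_i(e^{z+x_i}-1)}{e^{x_i}-1}=\prod_{i=1}^n\Big(x_i+(e^z-1)\frac{x_i}{1-e^{-x_i}}\Big).
\]
The component of $A(z)$ in $H^{2(n-j)}(X)$ is $z^jc_{n-j}+O(z^{j+1})$.

For small $z$, write $\Phi(z)=N\varphi(z)(1+\mu(z))$, where $\varphi(z)=N^{-1}\sum_p\operatorname{rank}(E^p)e^{pz}$ and $\mu(z)$ has positive cohomological degree. As $V$ is flat, $\Phi(0)=N$, so $\mu(z)=O(z)$. The component of $\mu(z)$ in $H^2(X)$ is $z\Lambda/N+O(z^2)$.

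Fix $t\geq0$, put $z=i\sqrt{Nt/m}$, and let $m\to\infty$. In the binomial expansion of $(1+\mu)^m$, the term $\binom ml\mu^l$ contributes to $H^{2j}(X)$ only if $l\leq j$. After multiplication by the complementary component of $A(z)$, this contribution is $O(m^l|z|^{l+j})=O(m^{(l-j)/2})$. So only the terms with $l=j$ survive, and
\[
\int_XA(z)(1+\mu(z))^m\longrightarrow q(t):=\sum_{j=0}^n\frac{(-t)^j}{j!}\,c_{n-j}\Lambda^j.
\]
Also $|\varphi(z)|^m\to e^{-Nvt/2}$, where $v\leq N^2/4$ is the variance of the probability distribution $\operatorname{rank}(E^p)/N$ on $\{0,\dots,N-1\}$. Thus \eqref{eq:fourier} becomes
\[
|q(t)|\leq e^{N^3t/8}\,c_n\qquad(t\geq0).
\]
In particular, the polynomial $q(t/N^3)$ is bounded by $2c_n$ on $[0,1]$. Its degree is at most $n$, so its coefficients are bounded by $C_nc_n$.
\end{proof}

\subsection{Twisted sections on a finite cover}
We need sections of a bundle after a twist whose intersection numbers are known exactly.

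\begin{lemma}\label{lem:gen}
Let $W$ be a vector bundle of rank $R$ on $X$ with vanishing rational Chern classes. Let $\lambda$ be an ample $\Q$-line bundle such that $W^\vee\langle\lambda\rangle$ is ample. Put $m=R+n$ and $k=m(R-1)$. Then there are a finite cover $\pi\colon Y\to X$ and a line bundle $L$ on $Y$ such that $L$ and $\pi^*W\otimes L$ are globally generated, and
\begin{equation}\label{eq:push}
\pi_*\big(c_1(L)^j\big)=\deg\pi\cdot\binom{k+j}{j}(m\lambda)^j\qquad(j\geq0).
\end{equation}
\end{lemma}

\begin{proof}
Let $p\colon\Pi\to X$ be the bundle of $m$-tuples of lines in $W$, which has relative dimension $k$. Let $\cO_i(-1)\subset p^*W$ be the tautological lines, and put $\zeta_i=c_1(\cO_i(1))$. Each $\zeta_i+\lambda$ is nef, and their sum $H$ is ample.

The locus where the lines fail to span $W$ has codimension at least $m-R+1=n+1$, so its dimension is less than $k$. Let $Y_1\subset\Pi$ be a general complete intersection of $k$ divisors in high multiples of $H$. It is smooth and irreducible, and it avoids that locus. It is also finite over $X$. Indeed, containing a given positive-dimensional component of a fiber imposes more than $n$ conditions on a divisor of high degree, so each successive divisor lowers the dimension of every fiber.

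The Segre classes of $W$ vanish in positive degree. Hence $p_*\big((\sum\zeta_i)^{k+i'}\big)=0$ for $i'\neq0$, and
\[
p_*(H^{k+j})=\binom{k+j}{j}(m\lambda)^j\,p_*(H^k).
\]
This is \eqref{eq:push} for the class $H|_{Y_1}$, and it persists on finite covers of $Y_1$.

Pass to a finite cover on which $\lambda$ is a line bundle, and let $L$ be the line bundle $\bigotimes_i(\cO_i(1)\otimes\lambda)$. Then $\pi^*W\otimes L$ is a quotient of $\bigoplus_iL\otimes\cO_i(-1)$. The bundles $L$ and $L\otimes\cO_i(-1)$ are ample. An ample line bundle becomes globally generated on a finite cover: extract roots of sections which generate one of its powers. One more finite cover therefore gives $Y$.
\end{proof}

\begin{theorem}\label{thm:higgs}
Suppose that $\pi_1(X)$ has a large complex representation. Let $\eta$ be a multivalued one-form, and let $(E,\theta)$ be a Higgs bundle of flat type and rank $N$. If $(\eta,\theta)$ is immersive on subvarieties, then
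\[
K_X^n\leq C_nN^{9n}\,(-1)^n\chi(X).
\]
\end{theorem}

\begin{proof}
Let $V$ be given by Lemma \ref{lem:nef}, and put $\Lambda=\Lambda_V$. The bundle $W=\End(E)$ is self-dual, has rank $N^2$, and has vanishing rational Chern classes. Apply Lemma \ref{lem:gen} with $\lambda=2\Lambda+\varepsilon h$, where $h$ is ample and $\varepsilon>0$ is rational. We may assume that $Y$ dominates the cover on which the branches $\eta_1,\dots,\eta_l$ are defined.

The Higgs field and these branches give a morphism
\[
(\pi^*W\oplus\cO_Y^{\oplus l})\otimes L\longrightarrow\pi^*\Omega_X^1\otimes L
\]
whose source is globally generated. Since $(\eta,\theta)$ is immersive on subvarieties, the locus where this morphism has rank $j$ has dimension at most $j$. On that locus, the image of a general section vanishes in codimension $j$, or nowhere. So the image $\xi$ of a general section has finitely many zeros.

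By Proposition \ref{prop:koszul} and \eqref{eq:push},
\[
K_X^n\leq n^n\sum_{j=0}^n\binom{k+j}{j}m^j\,c_{n-j}(2\Lambda+\varepsilon h)^j,
\]
where $m=N^2+n$ and $k=m(N^2-1)$. Here $\binom{k+j}{j}m^j\leq C_nN^{6j}$. Let $\varepsilon\to0$ and apply Proposition \ref{prop:clt}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(iii)}
In positive characteristic, this follows from part (i). In characteristic zero we may assume $K=\C$, because $\pi_1(X)$ is finitely generated. By Lemma \ref{lem:imm}, Theorem \ref{thm:higgs} applies with $N=\operatorname{rank}\bV$. So $K_X^n>0$ implies $(-1)^n\chi(X)>0$. \qed

\section{Representations over number fields}

The rank of $\bV$ in Theorem \ref{thm:large} is not controlled. For a representation defined over $\Q$, we now replace $\bV$ by a Higgs bundle of bounded rank.

\subsection{Twisted one-forms and unipotent monodromy}
The following is a form of the strictness principle used in \cite{EKPR}.

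\begin{lemma}\label{lem:strict}
Let $\rho$ be a complex representation of $\pi_1(X)$ with semisimplification $\sigma$. Let $f\colon C\to X$ be a morphism from a smooth projective curve. If
\[
f^*\colon H^1(X,\End\sigma)\to H^1(C,f^*\End\sigma)
\]
is zero, then $f^*\rho\cong f^*\sigma$.
\end{lemma}

\begin{proof}
Let $D=D'+D''$ be the flat connection of $\sigma$, viewed as the orthogonal direct sum of the Jordan--H\"older factors of $\rho$. Then $\rho$ is the monodromy of $D+a$, where $a=\sum_{k\geq1}a_k$ and the one-form $a_k$ lies on the $k$-th block superdiagonal. Flatness reads
\[
Da_k=-\sum_{i+j=k}a_i\wedge a_j.
\]

We may assume $D'a=0$. Indeed, suppose $D'a_i=0$ for $i<k$. Then $D'Da_k=0$, so $D'a_k$ is $D''$-closed. By the $D'D''$-lemma, $D'a_k=D'Dv$ for a section $v$ on the $k$-th superdiagonal. A unipotent gauge transformation replaces $a_k$ by $a_k-Dv$ and leaves the lower terms unchanged.

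Now write $a=\alpha+D'u$ with $\alpha$ harmonic. The form $f^*\alpha$ is harmonic and exact, hence zero. Thus $f^*a_k=D'f^*u_k$ for all $k$. If $f^*a_i=0$ for $i<k$, flatness gives $D''D'f^*u_k=0$, and the K\"ahler identities give $D'f^*u_k=0$. By induction, $f^*a=0$.
\end{proof}

\begin{proposition}\label{prop:rational}
Let $\rho\colon\pi_1(X)\to\GL(r,\Q)$ be large. Then there are a multivalued one-form $\eta$ and a Higgs bundle $(E,\theta)$ of flat type and rank $r^2+r+2n$ such that $(\eta,\theta)$ is immersive on subvarieties.
\end{proposition}

\begin{proof}
Let $s$ and $\eta$ be as in Theorem \ref{thm:fac}. Let $\sigma$ be the semisimplification of $\rho$, which is defined over $\Q$, and let $(E_0,\theta_0)$ be its Higgs bundle. Let $\mathcal H\cong H^1(X,\End\sigma)\otimes\C$ be the space of harmonic one-forms with values in $\End(E_0)$.

\smallskip
\emph{Step 1: the Higgs bundle.} There are $\alpha_1,\dots,\alpha_{2n}\in\mathcal H$ such that any tangent vector killed by all the $\alpha_i^{1,0}$ is killed by $\alpha^{1,0}$ for every $\alpha\in\mathcal H$. Indeed, the tangent directions which are not killed by all the $\alpha^{1,0}$ form an open subset of a manifold of complex dimension $2n-1$. Killing one such direction imposes at least $2n$ independent linear conditions on a $2n$-tuple. So the bad tuples form a set of measure zero.

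Since $D''\alpha_i=0$, the $\alpha_i$ define an extension of Higgs bundles
\[
0\to\End(E_0)\to E_1\to\cO_X^{\oplus2n}\to0.
\]
Its Higgs field has the blocks $\mathrm{ad}\,\theta_0$ and $(\alpha_i^{1,0})_i$. Put $(E,\theta)=E_0\oplus E_1$. Then $\theta$ kills $v$ if and only if $\theta_0(v)=0$ and $\alpha^{1,0}(v)=0$ for all $\alpha\in\mathcal H$.

\smallskip
\emph{Step 2: the vectors killed by $\eta$ and $\theta_0$.} Let $Z$ be a subvariety, and let $F$ be a resolution of a component of a general fiber of $s|_Z$. By Theorem \ref{thm:fac}(i), the pullback $\sigma_F$ is bounded in $\GL(r,\Q_p)$ for every prime $p$. So it preserves a lattice, and its image $\Gamma_F$ is discrete in $\GL(r,\C)$.

For the same reason, the trace of any element of $\pi_1(F)$ is bounded on the $\overline\Q_p$-points of the character variety of $X$. It is therefore locally constant on that variety. Since $\sigma$ deforms to a $\C$-VHS, and pullbacks of semisimple local systems are semisimple, $\sigma_F$ underlies a $\C$-VHS.

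We obtain a period map $F\to\Gamma_F\backslash\mathcal D$, whose differential is the pullback of $\theta_0$. Let $G$ be a component of a general fiber. It is a projective manifold on which $\sigma$ has finite monodromy. By \eqref{eq:kernel}, at the image $z$ of a general point of $G$, the vectors of $T_zZ$ killed by $\eta$ and $\theta_0$ are those tangent to $G$. It remains to show that the components of the forms $\alpha^{1,0}$ span the cotangent space of $G$ at a general point.

\smallskip
\emph{Step 3: a Hodge substructure.} Replace $G$ by a finite \'etale cover on which $\sigma$ is trivial. Each class in $H^1(X,\End\sigma)$ then pulls back to a matrix of classes on $G$. Let $H\subset H^1(G,\Q)$ be the span of all their entries.

The operator $\alpha\mapsto(\alpha^{0,1})^*-(\alpha^{1,0})^*$ preserves $\mathcal H$. To see this, take adjoints in the equations $D'\alpha=D''\alpha=0$ and separate the types. On $G$, the harmonic metric is constant in a flat frame. Hence $H_\C$ is stable under complex conjugation followed by the Weil operator. Since $H$ is rational, $H_\C$ is also stable under conjugation. So $H$ is a Hodge substructure.

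It defines a morphism from $G$ to a quotient of its Albanese variety. The differential of this morphism is given by $H^{1,0}$, that is, by the entries of the forms $\alpha^{1,0}$. Suppose the morphism were not generically finite onto its image. It would then contract a curve which is not contracted in $X$. On the normalization $C$ of this curve, $H$ pulls back to zero. By Lemma \ref{lem:strict}, $\rho$ would be trivial on $C$, contrary to largeness. So $H^{1,0}$ spans the cotangent space of $G$ at a general point.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} in the case when $K$ is a number field}
Restriction of scalars turns $\rho$ into a large representation with values in $\GL(rd,\Q)$. Proposition \ref{prop:rational} gives a Higgs bundle of rank
\[
N=(rd)^2+rd+2n\leq(2n+2)(rd)^2
\]
to which Theorem \ref{thm:higgs} applies. Hence $K_X^n\leq C_n(rd)^{18n}(-1)^n\chi(X)$. \qed

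\end{document}
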